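\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{pr}{Proposition}
\newtheorem{lm}{Lemma}
\newtheorem{theor}{Theorem}
\newtheorem{co}{Corollary}

\def\Proof{{\sl Proof.}\ }
\def\ord{\operatorname{ord}}
\def\lt{\operatorname{lt}}
\def\gr{\operatorname{gr}}
\def\ad{\operatorname{ad}}
\def\Aut{\operatorname{Aut}}
\newcommand{\ff}[1]{k(\!\langle #1\rangle\!)}
\newcommand{\wt}{\widetilde}

\title{Wild automorphisms of free skew fields and free Poisson fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k$ be a field of any characteristic and let $n\geq 3$. We construct an explicit wild automorphism of the free skew field $\ff{x_1,\ldots,x_n}$. It lies outside the group generated by the inner automorphisms and all automorphisms that preserve the skew subfield generated by $n-1$ of the variables. We also construct wild coordinates, and show that this group has infinite index and is not normal. The obstruction is found in the free Poisson field $P(x_1,\ldots,x_n)$. It shows in addition that $\Aut P(x_1,\ldots,x_n)$ is not generated by the Cremona group $\mathrm{Cr}_n(k)$ and the de Jonqui\`eres automorphisms.
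\end{abstract}

\section{Introduction}

In two variables, all automorphisms are tame for polynomial algebras \cite{Jung,Kulk}, for free associative algebras \cite{Czer,ML70} and, in characteristic zero, for free Poisson algebras \cite{MLTU}. This fails in three variables. In characteristic zero the Nagata automorphism of $k[x,y,z]$ is wild \cite{SU}, and so is the Anick automorphism of $k\langle x,y,z\rangle$ \cite{Um07}. The first of these results was recently extended to characteristic at least $7$ \cite{Kuroda}.

The birational theory has the same shape. By the theorem of Noether and Castelnuovo, the Cremona group $\mathrm{Cr}_2(\mathbb C)$ is generated by projective and de Jonqui\`eres transformations. Blanc, Lamy and Zimmermann \cite{BLZ} proved that these transformations do not generate $\mathrm{Cr}_n(\mathbb C)$ for $n\geq 3$; see \cite{LS} for another approach. Makar-Limanov and Umirbaev \cite{MLU} moved the two-variable theory in the noncommutative direction: in characteristic zero, every automorphism of the free Poisson field $P(x,y)$ comes from $\mathrm{Cr}_2(k)$.

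The fully noncommutative counterpart of a rational function field is the free skew field $\ff{x_1,\ldots,x_n}$, the universal field of fractions of the free associative algebra \cite{Cohn95}. Usnich \cite{Usnich} lifted $\mathrm{Cr}_2(\mathbb C)$ to outer automorphisms of a localization of $\mathbb C\langle x,y\rangle$. Particular noncommutative birational maps are studied in \cite{Kon,IS}, and finite groups of automorphisms in \cite{Pod,DV}. The basic examples of automorphisms are the inner ones and the \emph{elementary} ones, which change a single variable. Among the latter are $x_1\mapsto x_1^{-1}$ and $x_1\mapsto ax_1b+c$, where $a,b,c$ do not involve $x_1$ and $ab\neq0$. The tame generators problem for free skew fields asks whether inner and elementary automorphisms generate the whole group.

We know of no earlier counterexample, and the results quoted above do not provide one. The Anick automorphism becomes tame in the skew field, where it is the conjugate of $y\mapsto y+xz$ by $x\mapsto xz-zy$. Nor can one simply pass to the Cremona group, since an elementary automorphism such as $x\mapsto [y,z]x$ has no birational commutative specialization.

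We solve the problem in the negative for every $n\geq 3$ and over every field (Theorem \ref{t1}). In three variables a wild automorphism is
\begin{equation}\label{leg}
(x,y,z)\mapsto (X,\ y-Xx,\ z),\qquad X=(zy-yz)(zx-xz)^{-1}.
\end{equation}
In the variables $x_1,\ldots,x_m,z$ the example is $(y_0,\ldots,y_{m-1},z)$, where $x_0=y_m=1$ and
\begin{equation}\label{dual}
y_0z^jx_0+y_1z^jx_1+\ldots+y_mz^jx_m=0,\qquad 0\leq j<m.
\end{equation}
It remains wild when the elementary automorphisms are supplemented by all automorphisms that preserve the subfield generated by $n-1$ variables. We also construct wild coordinates (Theorem \ref{t2}). Finally, we show that the theorem of \cite{MLU} has no analogue for any $n\geq3$, even if all de Jonqui\`eres automorphisms are added to the Cremona group (Theorem \ref{t3}). We do not treat free skew fields in two variables, and we do not know whether our examples are stably tame.

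The proof degenerates the free skew field to the free Poisson field by means of the valuation of Cohn and Lichtman \cite{Cohn61,Li95,Li00}. Every system of free generators then gives $n$ commuting derivations of the Poisson field with values in its universal enveloping algebra. We single out a property of such derivations, called tangentiality, which passes from one of them to all the others. An elementary transformation keeps one of the derivations up to a factor, so it can neither create nor destroy this property.

Several ideas are borrowed. The enveloping algebra and its Fox derivatives are used as in \cite{UU10,MLU}. Passing to the leading part of a derivation is a standard device in the theory of locally nilpotent derivations \cite{ML96}. The last step of Proposition \ref{p1} is modelled on the ruled manifold criterion of Sluis and Rouchon in control theory \cite{Sluis,Rouchon}. The maps (\ref{leg}) and (\ref{dual}) are the classical Legendre transformation and the projective duality of curves, with differentiation replaced by $\ad z$; for noncommutative Wronskians see \cite{EGR}.

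Section 2 fixes the notation and lists the results we quote. Section 3 studies commuting derivations of free Poisson fields. In Section 4 we attach such derivations to automorphisms of free skew fields. The wild automorphisms are constructed in Section 5.

\section{Definitions and notations}

Throughout, $k$ is an arbitrary field, $n=m+1\geq 3$, and $z=x_n$. Derivations and automorphisms are $k$-linear. We need two auxiliary variables $t$ and $s$. Let $L$ be the free Lie algebra on $x_1,\ldots,x_n$, and let
$$
R=k\langle x_1,\ldots,x_n\rangle,\qquad D=\ff{x_1,\ldots,x_n},\qquad Q=P(x_1,\ldots,x_n).
$$
Thus $R$ is the enveloping algebra of $L$, and $Q$ is the field of fractions of the symmetric algebra $S(L)$, with the Poisson bracket that extends the bracket of $L$. The corresponding objects in the variables $x_1,\ldots,x_n,t,s$ are denoted by $\wt L,\wt R,\wt D,\wt Q$. They contain $L,R,D,Q$.

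For $0\neq a\in \wt R$ let $\deg a$ be the least $r$ such that $a$ is a linear combination of products of at most $r$ elements of $\wt L$. Put $\deg 0=-\infty$. All nonzero Lie elements have degree $1$, and $\gr \wt R=S(\wt L)$ by the Poincar\'e--Birkhoff--Witt theorem. We use four known facts.

\begin{itemize}
\item[(A)] Any map from the variables of a free skew field to a bimodule over this skew field extends to a unique derivation \cite[Section 5.8]{Cohn95}.
\item[(B)] Any $n$ elements that generate $D$ as a skew field over $k$ are the images of $x_1,\ldots,x_n$ under an automorphism \cite[Corollary 5.8.14]{Cohn95}.
\item[(C)] A ring with a filtration by nonnegative integers whose graded ring is a commutative domain embeds in a skew field, and its degree function extends to that skew field \cite{Cohn61,Li95}.
\item[(D)] For the enveloping algebra of a free Lie algebra, the skew field which it generates in (C) is the free skew field \cite{Li00}.
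\end{itemize}
By (C) and (D), we may fix an extension $\deg:\wt D\to\mathbb Z\cup\{-\infty\}$ such that $-\deg$ is a valuation.

Let $E_i$ be the skew subfield of $D$ generated by all $x_j$ with $j\neq i$. We call $\tau\in\Aut D$ a \emph{de Jonqui\`eres automorphism} if $\tau(E_i)=E_i$ for some $i$. Let $T$ be the group generated by the inner and the de Jonqui\`eres automorphisms. It contains all elementary automorphisms, hence all affine ones. An automorphism is called \emph{wild} if it is not in $T$. A \emph{coordinate} is an element $\phi(x_i)$ with $\phi\in\Aut D$. It is \emph{wild} if every such $\phi$ is wild. De Jonqui\`eres automorphisms of the Poisson field $Q$ are defined in the same way, using the Poisson subfields generated by $n-1$ variables.

Fix a basis $e_1,e_2,\ldots$ of $L$, so that $Q=k(e_1,e_2,\ldots)$. For $q\in Q$ let $h_q$ be the operator $\{q,\cdot\}$ on $\wt Q$. Let $U$ be the algebra generated by these operators and by the multiplications by elements of $Q$. We have
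\begin{equation}\label{rel}
h_q=\sum_i\frac{\partial q}{\partial e_i}h_{e_i},\qquad h_{\{a,b\}}=h_ah_b-h_bh_a,\qquad h_ab=bh_a+\{a,b\}.
\end{equation}
Hence $U$ is spanned as a left $Q$-space by the monomials $h^\alpha=h_{e_1}^{\alpha_1}h_{e_2}^{\alpha_2}\cdots$. Put $t_\alpha=h^\alpha t$ and $s_\alpha=h^\alpha s$. By the elimination theorem \cite[Ch.~II, \S2.9]{Bou}, these elements freely generate a Lie subalgebra of $\wt L$ complementary to $L$. Therefore
\begin{equation}\label{ind}
t_\alpha,\ s_\beta,\ \{t_\alpha,s_\beta\}\ \text{ are algebraically independent over } Q.
\end{equation}
In particular, the $h^\alpha$ form a $Q$-basis of $U$, and so do the words in $h_{x_1},\ldots,h_{x_n}$. Thus $U$ is the universal enveloping algebra $Q^e$ described in \cite[Proposition 1]{MLU}. We have $U=Q\oplus\Omega$, where $\Omega=Uh_{x_1}\oplus\ldots\oplus Uh_{x_n}$. The module $\Omega$ contains the space $H=\bigoplus_iQh_{e_i}$ spanned by all $h_q$.

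Let $U_r$ be the $Q$-span of the $h^\alpha$ with $|\alpha|\leq r$, so that $U_r=0$ for $r<0$. The \emph{order} $\ord u$ is the least $r$ with $u\in U_r$, and $\ord 0=-\infty$. Note that this is not the degree $\mathrm{hdeg}$ of \cite{MLU}: every nonzero element of $H$ has order $1$. By (\ref{rel}), $\gr U$ is a polynomial ring over $Q$ whose linear forms are the elements of $H$. Hence $\ord uv=\ord u+\ord v$. The image of $u\in U_r$ in $U_r/U_{r-1}$ is called its \emph{symbol of order $r$}.

\begin{lm}\label{l1}
Suppose that $f_1,\ldots,f_n$ generate $Q$ as a Poisson field. Then $h_{f_1},\ldots,h_{f_n}$ is a basis of the left $U$-module $\Omega$, and $x_i\mapsto f_i$ defines an automorphism of $Q$.
\end{lm}
\Proof By (\ref{rel}), the $h_{f_i}$ generate $\Omega$. By (C), $U$ embeds in a skew field, so a square matrix over $U$ with a one-sided inverse is invertible. This proves the first claim.

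Since $U=Q\oplus\bigoplus_iUh_{f_i}$, induction on length shows that the words in the $h_{f_i}$ are linearly independent over $Q$. Hence so are the elements $h_{e_j(f_1,\ldots,f_n)}=e_j(h_{f_1},\ldots,h_{f_n})$. By (\ref{rel}) and the Jacobian criterion, the $e_j(f_1,\ldots,f_n)$ are algebraically independent over $k$. So $x_i\mapsto f_i$ defines an endomorphism of $Q$, and it is onto. $\Box$

\medskip

A \emph{$U$-derivation} is a linear map $\Delta:Q\to U$ such that
$$
\Delta(ab)=a\Delta b+b\Delta a,\qquad \Delta\{a,b\}=h_a\Delta b-h_b\Delta a .
$$
It is determined by its values on any set of generators of the Poisson field $Q$. For $u\in U$, the map $\Delta u:q\mapsto(\Delta q)u$ is again a $U$-derivation. We also apply $\Delta$ to elements of $H$, by the rule $\Delta(\sum a_jh_{b_j})=\sum a_j\Delta b_j$. This is well defined by the first formula in (\ref{rel}).

Let $\Delta^t$ be the derivation of the Poisson field $\wt Q$ with
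$$
\Delta^tq=(\Delta q)t\quad (q\in Q),\qquad \Delta^tt=\Delta^ts=0.
$$
Define $\Delta^s$ similarly, with $\Delta^sq=(\Delta q)s$. We say that $U$-derivations $\Delta$ and $\Gamma$ \emph{commute} if $\Delta^t\Gamma^s=\Gamma^s\Delta^t$. This relation is symmetric but not reflexive. We call $\Gamma$ \emph{integrable} if it commutes with itself.

\section{Commuting derivations of free Poisson fields}

Let $M\subset\wt Q$ be the $Q$-span of all $t_\alpha s_\beta$ and $\{t_\alpha,s_\beta\}$. By (\ref{ind}) these elements form a basis of $M$. Regard $U$ as a left $Q$-space and write $\otimes$ for $\otimes_Q$. Define $Q$-linear maps $\pi,\lambda:M\to U\otimes U$ by
$$
\pi(t_\alpha s_\beta)=\lambda(\{t_\alpha,s_\beta\})=h^\alpha\otimes h^\beta,\qquad
\pi(\{t_\alpha,s_\beta\})=\lambda(t_\alpha s_\beta)=0.
$$
For $a,b\in Q$ the Leibniz identity gives
\begin{equation}\label{leib}
\{at_\alpha,bs_\beta\}=ab\{t_\alpha,s_\beta\}+\{a,b\}t_\alpha s_\beta-a(h_bt_\alpha)s_\beta+bt_\alpha(h_as_\beta).
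\end{equation}
It follows that $M$ is a $U$-module and that, for $u,v\in U$,
$$
\pi((ut)(vs))=\lambda(\{ut,vs\})=u\otimes v,\qquad \lambda((ut)(vs))=0.
$$
By the Jacobi identity, if $\omega\in H$ and $\lambda(w)=\sum_\alpha h^\alpha\otimes v_\alpha$, then
\begin{equation}\label{act}
\lambda(\omega w)=\sum_\alpha\bigl(\omega h^\alpha\otimes v_\alpha+h^\alpha\otimes\omega v_\alpha\bigr).
\end{equation}

\begin{lm}\label{l2}
Let $\Delta$ be a $U$-derivation and $v\in U_r$. Then $\Delta^t(vs)$ and $\Delta^s(vt)$ lie in $M$, and
\begin{align*}
\pi\Delta^t(vs)&\in U\otimes U_r, & \lambda\Delta^t(vs)&\in U\otimes U_{r-1},\\
\pi\Delta^s(vt)&\in U_r\otimes U, & \lambda\Delta^s(vt)&\in U_{r-1}\otimes U.
\end{align*}
\end{lm}
\Proof By symmetry it suffices to prove the first line. Let $M_r$ be the $Q$-span of the $t_\alpha s_\beta$ with $|\beta|\leq r$ and the $\{t_\alpha,s_\beta\}$ with $|\beta|\leq r-1$. By (\ref{leib}), $\{Ut,U_{r-1}s\}\subseteq M_r$. The Leibniz and Jacobi identities then give $h_qM_{r-1}\subseteq M_r$. We have $\Delta^ts=0$ and, for $q\in Q$,
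\begin{equation}\label{step}
\begin{aligned}
\Delta^t(q\,vs)&=(\Delta^tq)(vs)+q\,\Delta^t(vs),\\
\Delta^t(h_qvs)&=\{\Delta^tq,vs\}+h_q\Delta^t(vs).
\end{aligned}
\end{equation}
Induction on $r$ now shows that $\Delta^t(U_rs)\subseteq M_r$. $\Box$

\medskip

Suppose that $\Delta$ and $\Gamma$ commute, and let $\omega=\sum_j a_jh_{b_j}\in H$. Apply $\Delta^t$ to $(\Gamma\omega)s=\sum a_j\Gamma^sb_j$ and $\Gamma^s$ to $(\Delta\omega)t=\sum a_j\Delta^tb_j$. Subtracting, we get
\begin{equation}\label{cartan}
\Delta^t((\Gamma\omega)s)-\Gamma^s((\Delta\omega)t)=\sum_j\bigl((\Delta^ta_j)(\Gamma^sb_j)-(\Delta^tb_j)(\Gamma^sa_j)\bigr).
\end{equation}
The next lemma comes from applying $\lambda$ to this identity, and Proposition \ref{p1} from applying $\pi$.

\begin{lm}\label{l3}
Let $\Gamma$ be an integrable $U$-derivation and let $\omega_1,\omega_2\in H$ be linearly independent over $Q$. If $r=\max(\ord\Gamma\omega_1,\ord\Gamma\omega_2)\geq0$, then
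$$
\ord\bigl(\omega_1\Gamma\omega_2-\omega_2\Gamma\omega_1\bigr)=r+1.
$$
\end{lm}
\Proof Suppose that the order is smaller. Let $\xi_i$ be the symbol of $\omega_i$, and let $\gamma_i$ be the symbol of order $r$ of $\Gamma\omega_i$. Then $\xi_1\gamma_2=\xi_2\gamma_1$ in the polynomial ring $\gr U$. The linear forms $\xi_1,\xi_2$ are not proportional, so $\gamma_i=\xi_i\eta$ for a nonzero form $\eta$ of degree $r-1$. Choose $v\in U_{r-1}$ with symbol $\eta$. Then $\Gamma\omega_i-\omega_iv\in U_{r-1}$.

By Lemma \ref{l2}, we can write $\lambda\Gamma^t(vs)=\sum_\alpha h^\alpha\otimes v_\alpha$ with $v_\alpha\in U_{r-2}$. Lemma \ref{l2}, (\ref{step}) and (\ref{act}) give, modulo $U\otimes U_{r-2}$,
$$
\lambda\Gamma^t((\Gamma\omega_i)s)\equiv\lambda\Gamma^t(\omega_ivs)\equiv\Gamma\omega_i\otimes v+\sum_\alpha h^\alpha\otimes\omega_iv_\alpha .
$$
On the other hand, $\lambda$ kills the right side of (\ref{cartan}). Taking $\Delta=\Gamma$ there and using Lemma \ref{l2}, we obtain
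$$
\lambda\Gamma^t((\Gamma\omega_i)s)=\lambda\Gamma^s((\Gamma\omega_i)t)\in U_{r-1}\otimes U .
$$

Fix $\alpha$ with $|\alpha|=r$, and let $c_i\in Q$ be the coefficient of $h^\alpha$ in $\Gamma\omega_i$. Comparing the components along $h^\alpha\otimes U$, we find $c_iv+\omega_iv_\alpha\in U_{r-2}$. Thus $c_i\eta+\xi_i\zeta=0$ for $i=1,2$, where $\zeta$ is the symbol of order $r-2$ of $v_\alpha$. Hence $(c_1\xi_2-c_2\xi_1)\eta=0$, and so $c_1=c_2=0$. As $\alpha$ was arbitrary, this contradicts the definition of $r$. $\Box$

\medskip

For $q\in Q$ write $q'=\{z,q\}$. For $2\leq i\leq m$ put
$$
p_i=x_i'/x_1',\qquad \theta_i=h_{x_i}-p_ih_{x_1}\in H.
$$
There is at least one such $i$, because $n\geq3$. For a $U$-derivation $\Delta$ put
$$
a(\Delta)=\ord\Delta x_1,\qquad b(\Delta)=\max(\ord\Delta z,\ \ord\Delta\theta_2,\ \ldots,\ \ord\Delta\theta_m).
$$
We call $\Delta$ \emph{tangential} if $a(\Delta)>b(\Delta)$. In other words, the top symbol of the vector $(\Delta x_1,\ldots,\Delta x_m,\Delta z)$ is a nonzero multiple of the tangent vector $(x_1',\ldots,x_m',0)$. For $0\neq u\in U$, the derivation $\Delta u$ is tangential if and only if $\Delta$ is.

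\begin{pr}\label{p1}
Let $\Delta$ be a tangential $U$-derivation. Then every nonzero integrable $U$-derivation $\Gamma$ that commutes with $\Delta$ is tangential.
\end{pr}
\Proof Suppose that $\Gamma$ is not tangential, and put $r=b(\Gamma)$. Then $a(\Gamma)\leq r$, and $r\geq0$ because $\Gamma\neq0$. Choose $i$ with $\max(\ord\Gamma z,\ord\Gamma\theta_i)=r$. Applying $\Gamma$ to $x_1'p_i=x_i'$ and using (\ref{rel}), we get
\begin{align*}
x_1'\,\Gamma p_i&=(h_z\Gamma x_i-h_{x_i}\Gamma z)-p_i(h_z\Gamma x_1-h_{x_1}\Gamma z)\\
&=h_z\Gamma\theta_i-\theta_i\Gamma z+p_i'\,\Gamma x_1.
\end{align*}
By Lemma \ref{l3} for the pair $h_z,\theta_i$, it follows that
\begin{equation}\label{jump}
\ord\Gamma p_i=r+1.
\end{equation}

Now take $\omega=\theta_i$ in (\ref{cartan}) and apply $\pi$. This gives
$$
\Delta x_1\otimes\Gamma p_i=\Delta p_i\otimes\Gamma x_1+\pi\Delta^t((\Gamma\theta_i)s)-\pi\Gamma^s((\Delta\theta_i)t).
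$$
By Lemma \ref{l2}, the first two terms on the right lie in $U\otimes U_r$, and the third lies in $U_{b(\Delta)}\otimes U$. So the left side vanishes in $(U/U_{b(\Delta)})\otimes(U/U_r)$. This is impossible, since $\ord\Delta x_1>b(\Delta)$ and $\ord\Gamma p_i>r$. $\Box$

\section{Leading parts of derivations of free skew fields}

We give $\wt D$ the topology defined by $\deg$. By a \emph{fraction} over $\wt R$ we mean an element $bc^{-1}$ with $b,c\in\wt R$ and $c\neq 0$.

\begin{lm}\label{l4}
$(i)$ The fractions over $\wt R$ are dense in $\wt D$, and the fractions over $R$ are dense in $D$.

$(ii)$ Let $\partial$ be a derivation of $\wt D$, and let $d$ be an integer such that $\deg\partial e\leq d+1$ for all $e\in\wt L$. Then $\deg\partial a\leq\deg a+d$ for all $a\in\wt D$.
\end{lm}
\Proof Let $\partial$ be as in $(ii)$, and call $a$ \emph{good} if $\deg\partial a\leq\deg a+d$. The elements of $\wt R$ are good, and so are products and inverses of good elements. Consider the finer topology in which $a_j\to a$ means that both $\deg(a-a_j)$ and $\deg\partial(a-a_j)$ tend to $-\infty$. The operations of the skew field are continuous in this topology, and a limit of good elements is good. Let $K$ be the closure in it of the set of fractions over $\wt R$.

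Let $b,c\in\wt R$ with $c\neq0$. Put $b_0=b$ and $b_{j+1}=[b_j,c]$. Then
$$
c^{-1}b=\Bigl(\sum_{j<r}b_jc^{\,r-1-j}\Bigr)c^{-r}+c^{-1}b_rc^{-r}.
$$
The last term is good. Its degree is at most $\deg b-\deg c-r$, because $\gr\wt R$ is commutative. Hence $c^{-1}b\in K$.

The set of fractions is stable under adding an element of $\wt R$, multiplying by an element of $\wt R$ on the left, and dividing by a nonzero element of $\wt R$ on the right. So is $K$. The formulae
$$
bc^{-1}\cdot fg^{-1}=b(c^{-1}f)g^{-1},\qquad bc^{-1}+fg^{-1}=(b+f(g^{-1}c))c^{-1}
$$
now show that sums and products of fractions lie in $K$. The inverse of a nonzero fraction is a fraction. Thus $K$ is a skew subfield, and $K=\wt D$. This proves $(ii)$. The same argument with $\partial=0$, for $\wt R$ and for $R$, proves $(i)$. $\Box$

\medskip

By $(i)$, the ring $\gr\wt D$ is obtained from $S(\wt L)$ by inverting the nonzero homogeneous elements. We regard it as a subring of $\wt Q$. Then $\gr D\subset Q$. If $\deg a\leq r$, we write $\lt_ra$ for the image of $a$ in the component of degree $r$. The \emph{leading term} of $a\neq0$ is $\bar a=\lt_{\deg a}a$.

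A derivation $\partial$ as in $(ii)$ induces a derivation $\gr_d\partial$ of the field $\wt Q$, with
$$
(\gr_d\partial)(\lt_ra)=\lt_{r+d}(\partial a).
$$
Clearly, commuting derivations induce commuting derivations.

\begin{co}\label{c1}
$(i)$ If $\deg a\leq r$ and $\deg b\leq l$, then $\deg[a,b]\leq r+l-1$ and $\lt_{r+l-1}[a,b]=\{\lt_ra,\lt_lb\}$.

$(ii)$ In Lemma \ref{l4}$(ii)$ it is enough to assume $\deg\partial e\leq d+1$ for $e=x_1,\ldots,x_n,t,s$. Moreover, $\gr_d\partial$ is a derivation of the Poisson bracket.
\end{co}
\Proof For $e\in\wt L$, Lemma \ref{l4} applies to $\ad e$ with $d=0$. The derivations $\gr_0\ad e$ and $\{e,\cdot\}$ agree on $\wt L$, so they are equal. Hence the lemma applies to $\ad a$ with $d=r-1$, and $\gr_{r-1}\ad a$ agrees with $\{\lt_ra,\cdot\}$ on $\wt L$. This proves $(i)$. Both claims of $(ii)$ follow from $(i)$ and the identity $\partial[a,b]=[\partial a,b]+[a,\partial b]$. $\Box$

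\medskip

Let $DtD$ be the $D$-subbimodule of $\wt D$ generated by $t$.

\begin{lm}\label{l5}
The leading term of every nonzero element of $DtD$ lies in $Ut$.
\end{lm}
\Proof Let $V$ be the closure in $\wt D$ of $\sum_\alpha Dt_\alpha$. It is a left $D$-module. The $t_\alpha$ are linearly independent over $Q$, so the nonzero elements of $V$ have their leading terms in $Ut$. It remains to show that $VD\subseteq V$.

The space $V$ is stable under $\ad e$ for $e\in L$, whence $VR\subseteq V$. For $v\in V$ and $0\neq c\in R$ we have
$$
vc^{-1}=c^{-1}v+v_1c^{-1},\qquad v_1=c^{-1}[c,v]\in V,
$$
and $\deg v_1\leq\deg v-1$ by Corollary \ref{c1}. Iterating this formula gives $vc^{-1}\in V$. Now $VD\subseteq V$ by Lemma \ref{l4}$(i)$. $\Box$

\medskip

Let $\partial:D\to DtD$ be a nonzero derivation. By (A), it extends to a derivation $\partial^t$ of $\wt D$ that kills $t$ and $s$. Put $d=\max_i\deg\partial x_i-1$. By Corollary \ref{c1} and Lemma \ref{l5}, we have $\gr_d\partial^t=\Delta^t$ for a nonzero $U$-derivation $\Delta$. We call $\Delta$ the \emph{leading part} of $\partial$.

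For $0\neq v\in\wt D$, let $\delta_v$ be the derivation of $\wt D$ that kills $D$ and $s$ and sends $t$ to $v$. It is a map of $D$-bimodules, and $\gr_{\deg v-1}\delta_v$ sends $ut$ to $u\bar v$ for all $u\in U$. Evaluating on $x_1,\ldots,x_n$, we obtain three rules.

\begin{itemize}
\item[(a)] Let $\partial^s$ be the derivation of $\wt D$ that equals $\delta_s\partial$ on $D$ and kills $t$ and $s$. Then $\gr_d\partial^s=\Delta^s$.
\item[(b)] If $0\neq v\in DtD$ and $\bar v=ut$, then the derivation $\delta_v\partial:D\to DtD$ has leading part $\Delta u$. Here we use that $U$ has no zero divisors.
\item[(c)] If $0\neq c\in D$, then the derivation $\partial^c:a\mapsto c\,\partial(c^{-1}ac)\,c^{-1}$ has leading part $\Delta$. Indeed, conjugation changes neither degrees nor leading terms.
\end{itemize}

Let $\phi\in\Aut D$ and $f_j=\phi(x_j)$. By (A), for each $i$ there is a unique derivation $\partial_i:D\to DtD$ with $\partial_if_i=t$ and $\partial_if_j=0$ for $j\neq i$. Denote its leading part by $\Delta_i(\phi)$.

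\begin{pr}\label{p2}
$(i)$ For all $i$ and $j$, including $i=j$, the $U$-derivations $\Delta_i(\phi)$ and $\Delta_j(\phi)$ commute.

$(ii)$ If $\tau$ is an inner or a de Jonqui\`eres automorphism, then $\Delta_i(\phi)=\Delta_i(\phi\tau)u$ for some $i$ and some nonzero $u\in U$.
\end{pr}
\Proof The derivation $[\partial_i^t,\partial_j^s]$ kills $f_1,\ldots,f_n,t,s$, which generate $\wt D$. So it is zero, and $(i)$ follows from (a).

In both cases of $(ii)$ we have $\phi\tau(E_i)=c\,\phi(E_i)\,c^{-1}$ for some $i$ and some $0\neq c\in D$. The derivation $\partial_i^c$ vanishes on this subfield. Hence $v=\partial_i^c(\phi\tau(x_i))$ is nonzero. Let $\partial$ be the $i$-th derivation attached to $\phi\tau$. Then $\partial_i^c=\delta_v\partial$, since both sides agree on all $\phi\tau(x_j)$. Now apply (b) and (c). $\Box$

\medskip

We call $\phi\in\Aut D$ \emph{tangential} if some $\Delta_i(\phi)$ is tangential.

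\begin{co}\label{c2}
If $\phi$ is tangential, then $\Delta_j(\phi\tau)$ is tangential for all $j$ and all $\tau\in T$. Every tangential automorphism is wild.
\end{co}
\Proof By Propositions \ref{p1} and \ref{p2}$(i)$, if one of the $\Delta_j(\phi)$ is tangential, then all of them are. By Proposition \ref{p2}$(ii)$, $\phi\tau$ is then tangential whenever $\tau$ is an inner or a de Jonqui\`eres automorphism. The set of such $\tau$ is closed under inversion and generates $T$, which proves the first claim.

The derivation $\Delta_n(\mathrm{id})$ kills $x_1$, so it is not tangential. If $\phi\in T$ were tangential, taking $\tau=\phi^{-1}$ would give a contradiction. $\Box$

\section{Wild automorphisms}

For $a\in\wt D$ write $a'=[z,a]$, and let $a^{(j)}$ be the $j$-th iterate. By Corollary \ref{c1}, $\deg a'\leq\deg a$, and on leading terms this operation induces the one used in Section 3.

We need a remark on matrices. Let $A$ be a square matrix over $D$ with entries of degree at most $r$, and suppose that $\lt_rA$ is invertible over $Q$. Then $A$ is invertible, the entries of $A^{-1}$ have degree at most $-r$, and $\lt_{-r}A^{-1}=(\lt_rA)^{-1}$. Indeed, $z^{-r}A$ is a matrix over the valuation ring of $D$ which is invertible modulo the maximal ideal.

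Consider the Wronski matrix $W=(x_i^{(l)})_{1\leq i,l\leq m}$, with rows indexed by $i$. Its entries have degree $1$, and their leading terms are algebraically independent. So $W$ is invertible, and all entries of $W^{-1}$ have degree exactly $-1$. Let $(r_1,\ldots,r_m)$ be the last row of $W^{-1}$. Put $x_0=1$ and
$$
w=r_m^{-1},\qquad y_i=wr_i\quad(1\leq i\leq m),\qquad y_0=-\sum_{i=1}^my_ix_i .
$$
Then $y_m=1$, $\deg w=1$, and $\deg y_i=0$ for $i\geq1$. Also $\deg y_0=1$, because $\bar y_1,\ldots,\bar y_m$ are rational functions of the $x_i^{(l)}$ with $l\geq 1$. By construction,
\begin{equation}\label{wr}
\sum_{i=0}^my_ix_i^{(l)}=0\quad(0\leq l<m),\qquad \sum_{i=0}^my_ix_i^{(m)}=w.
\end{equation}
The first $m$ of these equations are equivalent to (\ref{dual}), since $z^ja=\sum_l\binom jl a^{(l)}z^{j-l}$.

\begin{lm}\label{l6}
$(i)$ The assignment $x_i\mapsto y_{i-1}$ $(1\leq i\leq m)$, $z\mapsto z$ defines an automorphism $\sigma$ of $D$.

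$(ii)$ The assignment $x_i\mapsto\bar y_{i-1}$ $(1\leq i\leq m)$, $z\mapsto z$ defines an automorphism $\bar\sigma$ of the Poisson field $Q$.

$(iii)$ The $U$-derivation $\Delta=\Delta_1(\sigma)$ is tangential. It sends $\bar y_0$ to $1$ and kills $\bar y_1,\ldots,\bar y_{m-1},z$.
\end{lm}
\Proof Put $w_{jl}=\sum_{i=0}^my_i^{(j)}x_i^{(l)}$, so that $w_{jl}'=w_{j+1,l}+w_{j,l+1}$. By (\ref{wr}) and induction on $j$,
\begin{equation}\label{pair}
w_{jl}=0\quad\text{if } j+l<m,\qquad w_{jl}=(-1)^jw\quad\text{if } j+l=m.
\end{equation}
Let $Y=(y_i^{(j)})$, with rows $0\leq j<m$ and columns $1\leq i\leq m$. Its entries have degree at most $0$. Since $x_0'=0$, we have $YW=(w_{jl})_{0\leq j<m,\,1\leq l\leq m}$. By (\ref{pair}), this matrix becomes triangular when the order of its columns is reversed, with diagonal entries $\pm w$ of degree $1$. Hence $\lt_0Y$ is invertible. So $Y$ is invertible, and the entries $c_{ij}$ of $Y^{-1}$ have degree at most $0$.

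The first column of $YW$ is $(0,\ldots,0,(-1)^{m-1}w)$. Therefore
\begin{equation}\label{last}
c_{i,m-1}=(-1)^{m-1}x_i'w^{-1}.
\end{equation}
The equations $w_{j0}=0$ for $0\leq j<m$ give
\begin{equation}\label{inv}
x_i=-\sum_{j=0}^{m-1}c_{ij}\,y_0^{(j)},\qquad 1\leq i\leq m.
\end{equation}
The $c_{ij}$ lie in the skew subfield generated by $y_1,\ldots,y_{m-1},z$. Thus $y_0,\ldots,y_{m-1},z$ generate $D$, and $(i)$ follows from (B).

The matrix $\lt_0Y$, and hence its inverse, has entries in the Poisson subfield generated by $\bar y_1,\ldots,\bar y_{m-1},z$. Applying $\lt_1$ to (\ref{inv}), we see that $\bar y_0,\ldots,\bar y_{m-1},z$ generate $Q$. So $(ii)$ follows from Lemma \ref{l1}.

Let $\partial$ be the derivation that sends $y_0$ to $t$ and kills $y_1,\ldots,y_{m-1},z$. By (\ref{inv}), $\partial x_i=-\sum_jc_{ij}t^{(j)}$. These elements have degree $1$, so $\Delta^t=\gr_0\partial^t$. This gives the stated values of $\Delta$. By (\ref{last}),
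$$
\Delta x_i=-\sum_j(\lt_0c_{ij})h_z^j\equiv(-1)^mx_i'\,\bar w^{-1}h_z^{m-1}\pmod{U_{m-2}}.
$$
Hence $a(\Delta)=m-1$ and $b(\Delta)\leq m-2$. $\Box$

\begin{theor}\label{t1}
Let $k$ be any field and $n\geq3$. The automorphism $\sigma$ of the free skew field $\ff{x_1,\ldots,x_n}$ is wild. That is, it is not a product of inner automorphisms and automorphisms that preserve the skew subfield generated by $n-1$ of the variables. In particular, inner and elementary automorphisms do not generate $\Aut\ff{x_1,\ldots,x_n}$.
\end{theor}
\Proof By Lemma \ref{l6}, $\sigma$ is a tangential automorphism. It is wild by Corollary \ref{c2}. $\Box$

\medskip

For $n=3$ and $(x_1,x_2)=(x,y)$ we have $y_1=-X$ and $y_0=-(y-Xx)$. So (\ref{leg}) differs from $\sigma$ by a linear automorphism, and it is wild as well.

\begin{co}\label{c3}
The subgroup $T$ has infinite index in $\Aut D$ and is not normal.
\end{co}
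\Proof Put $z_0=z$ and $z_j=z+(\ad x_1)^jx_2$ for $j\geq1$. Let $\rho_j$ be the elementary automorphism $z\mapsto z_j$. The elements $x_1,\ldots,x_m,z_j$ freely generate $L$, and the leading parts of Section 4 do not depend on a choice of free generators of $L$. So Proposition \ref{p1} and Lemma \ref{l6} apply with $z_j$ in place of $z$, and with the system $\rho_j\sigma(x_1),\ldots,\rho_j\sigma(x_n)$ in place of $y_0,\ldots,y_{m-1},z$. As in Corollary \ref{c2}, for every $\phi\in\rho_j\sigma T$ the derivation $\Gamma=\Delta_1(\phi)$ satisfies
$$
\ord(\Gamma x_2-q_j\Gamma x_1)<\ord\Gamma x_1,\qquad q_j=\{z_j,x_2\}/\{z_j,x_1\}.
$$
This inequality determines $q_j$. The $q_j$ are distinct, since they are reduced fractions whose denominators are pairwise nonproportional linear forms in $S(L)$. Hence the cosets $\rho_j\sigma T$ are distinct. In particular, $\sigma^{-1}\rho_1\sigma\notin T$. $\Box$

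\begin{theor}\label{t2}
Over any field and for any $n\geq3$, the element
$$
f=[y_1,[y_2,\ldots,[y_{m-1},z]\ldots]]+y_0z^{-m}
$$
is a wild coordinate of $\ff{x_1,\ldots,x_n}$. For $n=3$, the element $X$ in {\rm(\ref{leg})} is also a wild coordinate.
\end{theor}
\Proof The elements $f,y_1,\ldots,y_{m-1},z$ generate $D$, so $f$ is a coordinate by (B). The bracket $g=\{\bar y_1,\{\bar y_2,\ldots,\{\bar y_{m-1},z\}\ldots\}\}$ is nonzero by Lemma \ref{l6}$(ii)$. By Corollary \ref{c1}, the first summand of $f$ has degree $2-m$ and leading term $g$. The second has degree $1-m$. Hence $\bar f=g$.

Suppose that $f=\phi(x_i)$. Choose $j\neq i$ and put $\Gamma=\Delta_j(\phi)$. Then $\Gamma$ is nonzero and integrable, and $\Gamma g=0$.

If $a,b\in Q$ and $\{a,b\}\neq0$, then $h_a$ and $h_b$ are linearly independent over $Q$. By Lemma \ref{l3}, in this case $\Gamma\{a,b\}=0$ implies $\Gamma a=\Gamma b=0$. Applying this repeatedly to $g$, we find that $\Gamma$ kills $\bar y_1,\ldots,\bar y_{m-1},z$. By Lemma \ref{l6}, $\Gamma=\Delta_1(\sigma)u$ with $u=\Gamma\bar y_0\neq0$. So $\phi$ is tangential, and hence wild.

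Now let $n=3$ and $X=\phi(x_i)$. The leading term of $X$ is $p_2$, so $\Gamma=\Delta_j(\phi)$ kills $p_2$ for $j\neq i$. Formula (\ref{jump}) was derived for every nonzero integrable $\Gamma$ that is not tangential, and here its index can only be $2$. Therefore $\Gamma$ is tangential and $\phi$ is wild. $\Box$

\medskip

We end with the Poisson field itself. By Lemma \ref{l1}, every automorphism of $k(x_1,\ldots,x_n)$ extends uniquely to $Q$. Thus $\mathrm{Cr}_n(k)$ is a subgroup of $\Aut Q$.

\begin{theor}\label{t3}
Let $k$ be any field and $n\geq3$. The automorphism $\bar\sigma$ of the free Poisson field $P(x_1,\ldots,x_n)$ does not belong to the group generated by $\mathrm{Cr}_n(k)$ and the de Jonqui\`eres automorphisms.
\end{theor}
\Proof Let $\phi\in\Aut Q$ and $f_i=\phi(x_i)$. By Lemma \ref{l1}, the formula $h_q=\sum_i(\Delta_iq)h_{f_i}$ defines $U$-derivations $\Delta_1,\ldots,\Delta_n$, the Fox derivatives of $\phi$. Every $U$-derivation $\Gamma$ equals $\sum_j\Delta_j\cdot(\Gamma f_j)$. The derivation $[\Delta_i^t,\Delta_j^s]$ kills $f_1,\ldots,f_n,t,s$, so $\Delta_i$ and $\Delta_j$ commute for all $i,j$. By Proposition \ref{p1}, either all the $\Delta_i$ are tangential or none is. By Lemma \ref{l6}$(iii)$, the first alternative holds for $\bar\sigma$. The second holds for the identity.

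It remains to show that the first alternative passes from $\phi$ to $\phi\tau$ when $\tau$ is a de Jonqui\`eres automorphism or lies in $\mathrm{Cr}_n(k)$. Let $\Gamma_1,\ldots,\Gamma_n$ be the Fox derivatives of $\phi\tau$.

If $\tau$ preserves the Poisson subfield generated by the $x_j$ with $j\neq i$, then $\Gamma_i$ kills all $f_j$ with $j\neq i$. So $\Gamma_i=\Delta_iu$ with $u\neq0$, and $\Gamma_i$ is tangential.

If $\tau\in\mathrm{Cr}_n(k)$, then $\Gamma_i=\sum_j\Delta_jc_{ji}$ for an invertible matrix $(c_{ji})$ over $Q$. Put $r=\max_ja(\Delta_j)$. All $b(\Delta_j)$ are less than $r$, and hence so are all $b(\Gamma_i)$. Since the matrix is invertible, $a(\Gamma_i)=r$ for some $i$. This $\Gamma_i$ is tangential. $\Box$

\end{document}
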